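\documentclass[reqno]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand\proof{\par\noindent{\bf Proof}\ \ }
\newcommand\proofof[1]{\par\noindent{\bf Proof of #1}\ \ }
\newcommand\finproof{{\ }\hfill\rule{2mm}{2mm}\medskip\par}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Remark}[theorem]{Remark}
\newenvironment{remark}{\begin{Remark}\em}{\end{Remark}}
\newtheorem{Example}[theorem]{Example}
\newenvironment{example}{\begin{Example}\em}{\end{Example}}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\eps{\varepsilon}
\newcommand\HH{\mathcal{H}}
\newcommand\Wi{\mathcal{A}}
\newcommand\KK{\mathcal{K}}
\newcommand\LL{\mathcal{L}}
\newcommand\MM{\mathcal{M}}
\newcommand\bu{\mathbf{u}}
\newcommand\norm[1]{\left\Vert #1\right\Vert}
\newcommand\mean[1]{\langle #1\rangle}
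\newcommand\im{\mathop{\rm Im}}
\numberwithin{equation}{section}

\title{Almost periodicity and its failure\\ for semilinear vibrating strings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the equation $u_{tt}-u_{xx}+g(u)=0$ on an interval with fixed ends,
where $g$ is odd and real analytic. We show that, unless $g$ is linear or a
hyperbolic sine, it has smooth solutions of arbitrarily small amplitude which
converge exponentially to a periodic solution without being periodic. These
solutions are not recurrent, so they are neither almost periodic nor almost
automorphic. Thus only the linear and sinh-Gordon equations can have all their
solutions almost periodic. For $g(u)=u^3$, this settles in the negative the
question whether all finite energy vibrations of the cubic string are recurrent,
and we prove that the energies of the counterexamples are dense in $(0,\infty)$.
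\end{abstract}

\section{Introduction}
The vibrations of a linear string with fixed ends are among the classical
examples of almost periodic functions. It is natural to ask what remains of this
property for the semilinear equation
\begin{equation}\label{eq:string}
u_{tt}-u_{xx}+g(u)=0,\quad x\in(0,\pi),\qquad u(t,0)=u(t,\pi)=0.
\end{equation}
If there is a hyperbolic direction at some equilibrium, one easily finds solutions
which never come back near their initial state. The interesting case is that of an
increasing restoring force, for which the energy is convex and $0$ is the only
equilibrium. The model case is the cubic string, $g(u)=u^3$. Are all its finite
energy solutions almost periodic? Are they at least recurrent? The long time
behavior of this equation is one of the subjects of Haraux's list of open problems
\cite{haraux}.

The first aim of this paper is to answer both questions in the negative. The
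second is to find out how exceptional a positive answer would be. We prove that,
if $g$ is odd and real analytic, and if all solutions to \eqref{eq:string} are
recurrent, then
$$g(u)=mu\ \text{ with } m>-1,\qquad\text{or}\qquad
g(u)=A\sinh(\beta u)\ \text{ with } A,\beta>0.$$

The counterexamples converge to periodic solutions which oscillate rapidly in
space. At leading order, such a periodic solution is the sum of two waves
travelling in opposite directions. We attach a Hill operator to the profile of
these waves, and we show that a gap in the positive part of its spectrum makes the
periodic solution unstable. If there is no such gap, inverse spectral theory
determines the operator, and this leads to the hyperbolic sine.

Our solutions have relatively compact forward orbits. We do not decide whether all
orbits of the cubic string are relatively compact, nor whether a nonzero solution
can converge weakly to $0$.

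\paragraph{Historical comments}
Many families of recurrent solutions to \eqref{eq:string} are known. Periodic
solutions were found by Rabinowitz \cite{rabinowitz} with variational methods.
Small periodic solutions with badly approximable frequencies were constructed by
Lidskii and Shul'man \cite{LS}, Bambusi and Paleari \cite{BP}, and Berti and Bolle
\cite{BB03}. We use their Lyapunov--Schmidt reduction. Sets of frequencies of
positive measure were reached in \cite{GMP,BB06}. For quasi-periodic solutions in
the presence of a mass term, see \cite{poschel}.

Less is known about general solutions. Their oscillation properties were
established by Cazenave and Haraux \cite{CH}. Bambusi and Nekhoroshev \cite{BN}
proved stability over exponentially long times near the fundamental mode. For the
cubic equation on the circle, Friedlander \cite{friedlander} obtained recurrence
almost everywhere with respect to an invariant measure on a space of rough data.

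Nonrecurrent or unstable motions were known for strings with a nonlocal
nonlinearity, which have invariant subspaces of finite dimension, see Cazenave,
Haraux and Weissler \cite{CHW} and Cazenave and Weissler \cite{CW}. With periodic
or Neumann boundary conditions, the cubic equation has solutions which are constant
in space, and their instability is read off from Lam\'e's equation \cite{GKLS}.
Neither reduction is available for \eqref{eq:string}. We know of no earlier proof
that the cubic string with fixed ends has a finite energy solution which is not
almost periodic.

The link between travelling waves of Klein--Gordon equations on the line and Hill's
equation goes back to Scott \cite{scott}. Jones, Marangell, Miller and Plaza
\cite{JMMP} and Marangell and Miller \cite{MM} showed how gaps produce spectral
instability of these waves, and Lemma \ref{lem:gap} below is a version of their
observation. Finally, the sinh-Gordon equation on the circle was integrated by
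McKean \cite{mckean}. Klein--Gordon equations with higher symmetries were
classified by Zhiber and Shabat \cite{ZS}. Our hypothesis bears only on the
recurrence of solutions.

\paragraph{Organization of the paper}
Section \ref{sec:prelim} contains the notions of recurrence and the facts on Hill
operators that we need. In Section \ref{sec:periodic}, we construct periodic
solutions to a weakly nonlinear equation and prove that they are linearly unstable
under perturbations of large spatial period. In Section \ref{sec:main}, we rescale
these solutions and prove the main results.

\section{Recurrent motions and Hill operators}\label{sec:prelim}
\subsection{Notations and definitions}
Throughout, $g:\R\to\R$ is odd and real analytic, and $F(u)=\int_0^ug$. We say that
$g$ is {\em exceptional} if $g''=\lambda g$ for some $\lambda\geq0$, that is, if
$g(u)=mu$ or $g(u)=A\sinh(\beta u)$, with $m,A\in\R$ and $\beta>0$.

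We set $\T=\R/2\pi\Z$, and $\mean{f}$ is the mean of a function $f$ on $\T$.
Functions of $x\in(0,\pi)$ are identified with odd functions on $\T$. For
$k\geq0$, let $\HH^k$ be the space of pairs of odd functions in
$H^{k+1}(\T)\times H^k(\T)$. The energy space is $\HH=\HH^0$. The group $S(t)$ of
the free wave equation is unitary on each $\HH^k$ for the usual homogeneous norm.

A {\em solution} to \eqref{eq:string} is a mild solution such that $\bu=(u,u_t)$ is
continuous with values in $\HH$. Each initial state gives a unique maximal
solution, which depends smoothly on it and conserves the energy
$$\int_0^\pi\Bigl(\frac12u_t^2+\frac12u_x^2+F(u)\Bigr)\,dx.$$
If $F$ is bounded from below, all solutions are defined on $\R$.

\subsection{Almost periodicity, almost automorphy and recurrence}
A solution defined on $[0,\infty)$ is called {\em recurrent} if $\bu(t_k)$
converges weakly to $\bu(0)$ for some sequence $t_k\to+\infty$. We use weak
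convergence because this makes the counterexamples stronger.

Following Bochner \cite{bochner}, a continuous function $\bu:\R\to\HH$ is
{\em almost automorphic} if every real sequence has a subsequence $(s_k)$ such that
$\lim_k\lim_l\bu(t+s_l-s_k)=\bu(t)$ for all $t$. Almost periodic functions have
this property. Taking $s_k\to+\infty$ and $l$ much larger than $k$, we see that
$$\text{almost periodic}\ \Rightarrow\ \text{almost automorphic}\ \Rightarrow\
\text{recurrent}.$$

\begin{lemma}\label{lem:nonrec}
Let $u_*$ be a periodic solution, and let $u\neq u_*$ be a solution on
$[0,\infty)$ such that $\bu(t)-\bu_*(t)\to0$ in $\HH$ as $t\to+\infty$. Then $u$ is
not recurrent.
\end{lemma}
\proof
All weak limit points of $\bu(t)$ as $t\to+\infty$ lie on the orbit of $\bu_*$. If
$\bu(0)$ is one of them, $u$ is a time translate of $u_*$. Then $\bu-\bu_*$ is
periodic and tends to $0$, so it vanishes.
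\finproof

\subsection{Gaps of Hill operators}
Let $P$ be a smooth real $\pi$-periodic function, and consider the operator
$\LL_P=-d^2/d\xi^2-P$ on $L^2(\R)$. We use the following classical facts, see
\cite{MW} for the first two.
\begin{itemize}
\item[({\bf H1})] The $\pi$-periodic eigenvalues $\lambda_j$ and the
$\pi$-antiperiodic eigenvalues $\mu_j$, counted with multiplicity, satisfy
$$\lambda_0<\mu_1\leq\mu_2<\lambda_1\leq\lambda_2<\mu_3\leq\mu_4<\cdots.$$
The spectrum of $\LL_P$ is obtained by removing from $[\lambda_0,\infty)$ the
{\em gaps} $(\mu_1,\mu_2)$, $(\lambda_1,\lambda_2),\dots$ A real antiperiodic
eigenfunction has exactly one zero in $[0,\pi)$ if, and only if, its eigenvalue is
$\mu_1$ or $\mu_2$.

\item[({\bf H2})] For complex $z$, the two Floquet multipliers of
$\LL_P\psi=z\psi$ over the period $2\pi$ have product $1$. They have modulus $1$
if, and only if, $z$ is in the spectrum.

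\item[({\bf H3})] (Borg \cite{borg}, Hochstadt \cite{hochstadt}) If all gaps are
empty, $P$ is constant. If exactly one gap is nonempty, then
$P''+3P^2=A_1P+A_0$ for some constants $A_0,A_1$.
\end{itemize}

\begin{lemma}\label{lem:gap}
Assume that the spectrum of $\LL_P$ contains a negative number and omits a positive
number. Then there exist a complex number $\zeta_0$ with $\im\zeta_0>0$, a real
number $\kappa$ with $2\kappa\notin\Z$, and a smooth function $w\neq0$ on $\T$, such
that $\psi(\xi)=e^{i(\kappa+\zeta_0)\xi}w(\xi)$ solves $\LL_P\psi=\zeta_0^2\psi$.
In terms of Fourier coefficients,
\begin{equation}\label{eq:bloch}
(j+\kappa)(j+\kappa+2\zeta_0)\,w_j=(Pw)_j,\qquad j\in\Z.
\end{equation}
\end{lemma}
\proof
Let $D$ be the open first quadrant. For $\zeta\in D$, the number $z=\zeta^2$ is not
real, so exactly one multiplier $\rho(\zeta)$ has modulus less than $1$. The
function
$$f(\zeta)=\rho(\zeta)e^{-2\pi i\zeta}$$
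is holomorphic on $D$. Its modulus extends continuously to $\overline D$, because
the smaller modulus of the two multipliers depends continuously on $z$.

If $y>0$ and $y^2$ is not in the spectrum, then $|f|(y)<1$. If $y>0$ and $-y^2$ is
in the spectrum, then $|f|(iy)=e^{2\pi y}>1$. Thus $f(D)$ is a connected open set
with points on both sides of the unit circle, and it contains an arc of this
circle. Choose $\zeta_0\in D$ with $f(\zeta_0)=e^{2\pi i\kappa}\neq\pm1$, $\kappa$
real, and let $\psi$ be a Floquet solution with multiplier $\rho(\zeta_0)$.
\finproof

\section{Periodic vibrations of weakly nonlinear strings}\label{sec:periodic}
In this section, we look for functions $U(\theta,x)$ on $\T^2$, odd in $x$, such
that
\begin{equation}\label{eq:weak}
\omega^2U_{\theta\theta}-U_{xx}+\eps g(U)=0,
\end{equation}
where $\eps>0$ is small and $\omega$ is close to $1$. If $\eps=n^{-2}$ for an
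integer $n$, then $U(n\omega t,nx)$ is a periodic solution to \eqref{eq:string}.

\subsection{Profiles}
For continuous functions $\eta$ on $\T$ and $f$ on $\T^2$, we set
\begin{gather*}
V_\eta(\theta,x)=\eta(\theta+x)-\eta(\theta-x),\qquad
G_\eta(s)=\mean{g(s-\eta)},\\
Mf(\xi)=\frac1{2\pi}\int_0^{2\pi}f(\xi-y,y)\,dy.
\end{gather*}
The function $G_\eta$ is real analytic on $\R$. If $f_{lj}$ is the Fourier
coefficient of $f$ along $e^{i(l\theta+jx)}$, then $(Mf)_j=f_{jj}$. Since
$V_\eta(\xi-y,y)=\eta(\xi)-\eta(\xi-2y)$, we have
\begin{equation}\label{eq:averages}
M\bigl(g(V_\eta)\bigr)=G_\eta(\eta),\qquad
M\bigl(g'(V_\eta)\bigr)=G'_\eta(\eta).
\end{equation}

We call $\eta$ {\em symmetric} if it is odd and $\eta(\xi+\pi)=-\eta(\xi)$. In this
case $\eta(\pi-\xi)=\eta(\xi)$, and $G_\eta$ is odd. A {\em profile} is a pair
$(\eta,\Omega)$, where $\Omega\neq0$ is real and $\eta\neq0$ is a symmetric $C^2$
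function, nonnegative on $[0,\pi]$, such that
\begin{equation}\label{eq:profile}
\Omega\eta''+G_\eta(\eta)=0\qquad\text{and}\qquad
P:=\frac{G'_\eta(\eta)}{\Omega}>0 .
\end{equation}
The function $P$ is smooth and $\pi$-periodic. We say that the profile is
{\em unstable} if $\LL_P$ satisfies the hypothesis of Lemma \ref{lem:gap}.

\begin{proposition}\label{prop:rigid}
(Small profiles are unstable)
If a profile $(\eta,\Omega)$ is not unstable, then $G_\eta''=\lambda G_\eta$ on $\R$
for some $\lambda\geq0$. Consequently, if $g$ is not exceptional, there exists
$\delta_0>0$ such that every profile with $\norm{\eta}_\infty\leq\delta_0$ is
unstable.
\end{proposition}
\proof
Write $G=G_\eta$, and assume that the profile is not unstable.

{\em First step }
The odd function $G/\Omega$ is strictly increasing on the range of $\eta$. Hence
$\eta$ is concave on $[0,\pi]$, it is positive on $(0,\pi)$, and $\eta''<0$ there.
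The antiperiodic function $\psi=\eta'$ therefore has exactly one zero in $[0,\pi)$,
namely $\pi/2$. Differentiating \eqref{eq:profile}, we get $\LL_P\psi=0$. By
({\bf H1}), we have $0\in\{\mu_1,\mu_2\}$, so $\lambda_0<0$. As the profile is not
unstable, the spectrum contains $(0,\infty)$. Thus $\mu_2=0$, and all gaps except
possibly the first are empty.

\medskip
{\em Second step }
Let us show that $G''=\lambda G$ for some real $\lambda$. By analyticity, it is
enough to check this on the range of $\eta$. If $P$ is constant, we take
$\lambda=0$. Otherwise, ({\bf H3}) shows that $\mu_1<\mu_2$ and that $R=P-A_1/2$
solves
$$R'''+4PR'+2P'R=0.$$
The solutions to this equation are spanned by $\psi^2$, $\psi\varphi$ and
$\varphi^2$, where $\varphi$ is a solution to $\LL_P\varphi=0$ independent of
$\psi$. The antiperiodic eigenvalue $0$ is simple, so
$\varphi(\cdot+\pi)=-\varphi+b\psi$ with $b\neq0$. It follows that the only
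$\pi$-periodic elements of this span are the multiples of $\psi^2$. Therefore
$$P=\frac{A_1}2-\frac\lambda2\,\eta'^2$$
for some real $\lambda$. Differentiating and using \eqref{eq:profile}, we obtain
$G''(\eta)\eta'=\lambda G(\eta)\eta'$, which proves the claim.

\medskip
{\em Third step }
Assume that $\lambda=-k^2$ with $k>0$, and let $h=\max\eta$. Then
$G(s)/\Omega=(\alpha/k)\sin ks$ for some $\alpha$, and $P=\alpha\cos k\eta$. Since
$P>0$, we have $\alpha>0$ and $0<kh<\pi/2$. Equation \eqref{eq:profile} gives
$\eta'^2=2\alpha k^{-2}(\cos k\eta-\cos kh)$. The function $\chi=\sin(k\eta/2)$
satisfies
$$-\chi''=\Bigl(\alpha\cos^2\frac{k\eta}2+\frac{k^2}4\eta'^2\Bigr)\chi
=\Bigl(P+\alpha\sin^2\frac{kh}2\Bigr)\chi .$$
It is an antiperiodic eigenfunction with one zero in $[0,\pi)$ and a positive
eigenvalue. This contradicts $\mu_2=0$. Thus $\lambda\geq0$.

\medskip
{\em Fourth step }
Suppose that there are profiles which are not unstable and for which
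$\norm{\eta}_\infty\to0$. Along this sequence, $G_\eta\to g$ and $G_\eta''\to g''$
pointwise. If $g\neq0$, evaluation at a point where $g$ does not vanish shows that
the corresponding numbers $\lambda\geq0$ converge. Hence $g$ is exceptional.
\finproof

\begin{example}{\bf (Cubic and sinh-Gordon strings)}
If $g(u)=u^3$ and $\eta$ is symmetric, then $G_\eta(s)=s^3+3\mean{\eta^2}s$, so all
profiles are unstable. If $g(u)=\sinh u$, then
$G_\eta(s)=\mean{\cosh\eta}\sinh s$, which is the case left open by Proposition
\ref{prop:rigid}.
\end{example}

\subsection{Existence of periodic solutions}
We avoid small divisors by a special choice of frequencies, as in \cite{LS,BP,BB03}.

\begin{lemma}\label{lem:divisors}
Let $\omega=1+1/(N+\sqrt2)$, where $N\in\Z$ and $|N|\geq4$. Then
$|j^2-\omega^2l^2|\geq1/16$ for all integers $l,j$ with $j\neq0$ and $|l|\neq|j|$.
\end{lemma}
\proof
We may assume $l\geq0$ and $j\geq1$. Set $b=N+\sqrt2$ and $d=j-l\neq0$, so that
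$\omega l-j=(l-db)/b$. If $l\leq|db|/2$, then $|\omega l-j|\geq1/2$ and
$\omega l+j\geq1$. Otherwise, since the distance from $d\sqrt2$ to $\Z$ is at least
$1/(4|d|)$, we have $|\omega l-j|\geq1/(4|db|)\geq1/(8l)$, while
$\omega l+j\geq l/2$.
\finproof

\begin{proposition}\label{prop:exist}
(Periodic solutions near a small profile)
Assume that $g$ is not linear. Let $\delta>0$, and let a sequence of positive
numbers $\eps\to0$ be given. There exist a profile $(\eta,\Omega)$ with
$\norm{\eta}_\infty\leq\delta$ and, along a subsequence, frequencies
$\omega_\eps\to1$ and smooth solutions $U_\eps$ to \eqref{eq:weak}, odd in $x$ and
even in $\theta$, such that
$$\frac{\omega_\eps^2-1}{\eps}\to\Omega,\qquad U_\eps\to V_\eta,\qquad
\partial_\theta U_\eps\to\partial_\theta V_\eta,$$
the last two limits being uniform on $\T^2$.
\end{proposition}
\proof
{\em First step } We begin with the reduction. Let $\Wi$ be the Banach algebra of
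real functions on $\T^2$ with norm $\norm f=\sum|f_{lj}|$, and let $\Wi_o$ be the
subspace of functions which are odd in $x$. Choose $R>0$ such that the Taylor series
of $g$ at $0$ converges absolutely on $[-3R,3R]$. Then $U\mapsto g(U)$ is smooth
near the ball of radius $2R$ of $\Wi_o$, and is bounded and Lipschitz on this ball.

Let $\Pi$ be the projection of $\Wi_o$ on the modes $|l|=|j|$. We have
$\Pi f=V_{Mf}$. For $\omega$ as in Lemma \ref{lem:divisors}, the operator
$L=\omega^2\partial_\theta^2-\partial_x^2$ has an inverse of norm at most $16$ on
$\ker\Pi$. For small $\eps$ and for $V\in\Pi\Wi_o$ with $\norm V<R$, the contraction
principle gives a unique solution $Y=Y_\eps(V)\in\ker\Pi$, $\norm Y\leq R$, to
$$Y=-\eps L^{-1}(I-\Pi)\,g(V+Y).$$
The mapping $Y_\eps$ is smooth and commutes with translations in $\theta$. Both
$Y_\eps$ and its derivative are $O(\eps)$, uniformly in $V$ and $\omega$. For $\eta$
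of mean zero, $U=V_\eta+Y_\eps(V_\eta)$ solves \eqref{eq:weak} provided that
\begin{equation}\label{eq:bif}
-\frac{\omega^2-1}{\eps}\,\eta''=H_\eps(\eta),\qquad\text{where}\quad
H_\eps(\eta):=M\bigl(g(V_\eta+Y_\eps(V_\eta))\bigr).
\end{equation}
If $\eta$ is symmetric, $V_\eta$ is even and $\pi$-antiperiodic in $\theta$. The
iteration which defines $Y_\eps$ preserves these properties, so $U$ has them too,
and $H_\eps(\eta)$ is symmetric. By \eqref{eq:averages},
$H_\eps(\eta)=H_0(\eta)+O(\eps)$ in the uniform norm, where $H_0(\eta)=G_\eta(\eta)$.

\medskip
{\em Second step } We construct an invariant set of shapes. Set
$$\ell(f)=\frac2\pi\int_0^\pi f(\xi)\sin\xi\,d\xi,\qquad
N_k\varphi(\xi)=\mean{(\varphi(\xi)-\varphi)^k}\quad(k\text{ odd}).$$
Let $\varphi$ be symmetric, with $\ell(\varphi)=1$ and $0\leq\varphi\leq2$ on
$[0,\pi]$. The odd moments of $\varphi$ vanish, so the binomial formula gives
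$\varphi^k\leq N_k\varphi\leq4^k$ on $[0,\pi]$. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
(\pi/4)^{k-1}\leq\ell(N_k\varphi)\leq 4^{k+1}/\pi .
\end{equation}
Let $cu^p$ be the first nonzero term of the Taylor series of $g$, and set
$C_1=1+4^p(4/\pi)^{p-1}$. Let $\KK$ be the set of $C^1$ functions $\varphi$ as above
such that $\varphi'$ is $C_1$-Lipschitz. It is convex and compact in $C^1(\T)$, and
it contains the sine function. The mapping $\varphi\mapsto V_\varphi$ is continuous
from $\KK$ to $\Wi$, and $\partial_\theta V_\varphi$ is bounded in $\Wi$.

For a symmetric continuous $f$ with $\ell(f)\neq0$, let $\Phi[f]$ be the symmetric
solution to $-\Phi''=f/\ell(f)$. Then $\ell(\Phi[f])=1$. For $\varphi\in\KK$, the
function $\Phi=\Phi[N_p\varphi]$ satisfies $|\Phi''|\leq C_1-1$ and is concave on
$[0,\pi]$. If $h=\Phi(\pi/2)$ is its maximum, we have
$(2h/\pi)\min(\xi,\pi-\xi)\leq\Phi(\xi)\leq h$ on $[0,\pi]$. Applying $\ell$, we find
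$\pi/4\leq h\leq\pi^2/8$, so that
$$\tfrac12\min(\xi,\pi-\xi)\leq\Phi(\xi)\leq\pi^2/8,\qquad\xi\in[0,\pi].$$
Consequently,
\begin{equation}\label{eq:room}
\norm{\Phi[f]-\Phi[N_p\varphi]}_{C^2}\leq\tfrac12\ \Rightarrow\ \Phi[f]\in\KK .
\end{equation}

\medskip
{\em Third step } We solve \eqref{eq:bif} with $\eta=a\varphi$, where $a>0$ and
$\varphi\in\KK$. As $g$ is not linear, we can write $g(u)=mu+c'u^r+O(u^{r+2})$, with
$r\geq3$ odd and $c'\neq0$. Set $\Lambda_\eps(a,\varphi)=\ell(H_\eps(a\varphi))/a$.
As $a\to0$, uniformly on $\KK$,
\begin{align*}
H_0(a\varphi)&=ca^p\bigl(N_p\varphi+O(a^2)\bigr),\\
\Lambda_0(a,\varphi)&=m+c'a^{r-1}\bigl(\ell(N_r\varphi)+O(a^2)\bigr).
\end{align*}
By \eqref{eq:jensen}, there exist $0<b_1<b_2$ and $a_2\in(0,\delta/2]$ such that, for
$0<a\leq a_2$ and $\varphi\in\KK$,
\begin{gather*}
\norm{V_{a\varphi}}<R,\qquad \Lambda_0(a,\varphi)/c>0,\qquad
\norm{\Phi[H_0(a\varphi)]-\Phi[N_p\varphi]}_{C^2}\leq\tfrac14,\\
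b_1a^{r-1}\leq\bigl(\Lambda_0(a,\varphi)-m\bigr)/c'\leq b_2a^{r-1}.
\end{gather*}
We also take $a_2$ so small that $g'(u)/c>0$ for $0<|u|\leq4a_2$. Set
$\Omega=m+c'b_1a_2^{r-1}/2$, and choose $a_1\in(0,a_2)$ with
$b_2a_1^{r-1}<b_1a_2^{r-1}/2$. Then
\begin{equation}\label{eq:signs}
\frac{\Lambda_0(a_1,\varphi)-\Omega}{c'}<0<\frac{\Lambda_0(a_2,\varphi)-\Omega}{c'},
\qquad\varphi\in\KK .
\end{equation}
In particular, $\Omega$ lies between two numbers of the sign of $c$, so
$\Omega/c>0$.

Define $\omega_\eps$ as in Lemma \ref{lem:divisors}, with
$N=\lfloor2/(\eps\Omega)\rfloor$. Then
$\Omega_\eps:=(\omega_\eps^2-1)/\eps\to\Omega$. For small $\eps$, by compactness,
\eqref{eq:signs} remains true with $\Lambda_\eps$ and $\Omega_\eps$, and
\eqref{eq:room} shows that $\Phi[H_\eps(a\varphi)]\in\KK$ for all
$(a,\varphi)\in[a_1,a_2]\times\KK$. Let ${\rm pr}$ be the nearest point projection
of $\R$ on $[a_1,a_2]$. By Schauder's theorem, the mapping
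$$(a,\varphi)\mapsto\Bigl({\rm pr}\Bigl(a-
\frac{\Lambda_\eps(a,\varphi)-\Omega_\eps}{c'}\Bigr),\
\Phi[H_\eps(a\varphi)]\Bigr)$$
has a fixed point in $[a_1,a_2]\times\KK$. The sign conditions exclude $a=a_1$ and
$a=a_2$. Hence $\Lambda_\eps(a,\varphi)=\Omega_\eps$, and $\eta_\eps=a\varphi$
solves \eqref{eq:bif}. We set $U_\eps=V_{\eta_\eps}+Y_\eps(V_{\eta_\eps})$.

\medskip
{\em Fourth step } Along a subsequence, $\eta_\eps$ converges in $C^1$ to a function
$\eta=a\varphi$ with $(a,\varphi)\in[a_1,a_2]\times\KK$. Passing to the limit in
\eqref{eq:bif}, we get $\Omega\eta''+G_\eta(\eta)=0$. Since $|\eta|\leq2a_2$ and
$\eta$ is not constant, the choice of $a_2$ gives $G'_\eta(\eta)/\Omega>0$. Thus
$(\eta,\Omega)$ is a profile. The uniform limits follow from $Y_\eps(V)=O(\eps)$ and
$\partial_\theta Y_\eps(V)=DY_\eps(V)\,\partial_\theta V=O(\eps)$, where
$V=V_{\eta_\eps}$.

Let us finally check that $U_\eps$ is smooth. Let $\Wi^k$ be the set of $f\in\Wi$
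such that $\partial_\theta^kf\in\Wi$, or equivalently such that
$s\mapsto f(\cdot+s,\cdot)$ is of class $C^k$ with values in $\Wi$. If
$U_\eps\in\Wi^k$, then $g(U_\eps)\in\Wi^k$, and \eqref{eq:bif} gives
$V\in\Wi^{k+2}$. As $Y_\eps$ is smooth and commutes with translations,
$U_\eps\in\Wi^{k+2}$. By induction, all $\theta$-derivatives of $U_\eps$ are in
$\Wi$. Equation \eqref{eq:weak} then gives the derivatives with respect to $x$.
\finproof

\subsection{Instability under perturbations of large period}

\begin{proposition}\label{prop:floquet}
(A Floquet multiplier off the unit circle)
Let $(\eta,\Omega)$, $\omega_\eps$ and $U_\eps$ be as in Proposition
\ref{prop:exist}, and assume that the profile is unstable. Let $n_\eps$ be integers
which tend to $+\infty$ as $\eps\to0$. For small $\eps$, the equation
\begin{equation}\label{eq:linear}
v_{tt}-v_{xx}+\eps g'\bigl(U_\eps(\omega_\eps t,x)\bigr)v=0
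\end{equation}
has a smooth complex solution $v\neq0$, odd and $2\pi n_\eps$-periodic in $x$, such
that $v(t+2\pi/\omega_\eps,x)=\rho\,v(t,x)$ for some $\rho$ with $|\rho|<1$.
\end{proposition}
\proof
Let $\zeta_0$, $\kappa$ and $w$ be given by Lemma \ref{lem:gap}. Set
$\kappa_\eps=\lfloor n_\eps\kappa\rfloor/n_\eps$. Then $\kappa_\eps\to\kappa$, and
$2\kappa_\eps\notin\Z$ for small $\eps$. The functions $Q_\eps=g'(U_\eps)$ converge
uniformly to $Q=g'(V_\eta)$. We regard them as multiplication operators on
$L^2(\T^2)$.

{\em First step } For $\im\zeta>0$, we look for a solution of the form
\begin{equation}\label{eq:ansatz}
v(t,x)=e^{i\eps\Omega\zeta t}\,e^{i\kappa_\eps(\omega_\eps t+x)}\,
W(\omega_\eps t,x),
\end{equation}
where $W$ is a function on $\T^2$. Equation \eqref{eq:linear} becomes
$(I+B_\eps(\zeta)Q_\eps)W=0$, where $B_\eps(\zeta)$ is the Fourier multiplier with
symbol
$$b^\eps_{lj}=-\frac{\eps}{d^+_{lj}\,d^-_{lj}},\qquad
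d^\pm_{lj}=\omega_\eps(l+\kappa_\eps)+\eps\Omega\zeta\pm(j+\kappa_\eps).$$
Both factors $d^\pm_{lj}$ have modulus at least $\eps|\Omega|\im\zeta$. The larger
of the two moduli dominates those of their half sum and half difference. Hence
\begin{equation}\label{eq:symbol}
|b^\eps_{lj}|\leq\frac1{|\Omega|\,\im\zeta\,
\max\bigl(|j+\kappa_\eps|,\ |\omega_\eps(l+\kappa_\eps)+\eps\Omega\zeta|\bigr)} .
\end{equation}
Thus $B_\eps(\zeta)$ maps $H^k(\T^2)$ to $H^{k+1}(\T^2)$, it is compact on
$L^2(\T^2)$, and it depends holomorphically on $\zeta$.

\medskip
{\em Second step } We claim that $B_\eps(\zeta)$ converges in operator norm, locally
uniformly in $\zeta$, to the multiplier $B(\zeta)$ with symbol
$$b_{jj}=-\frac1{\Omega(j+\kappa)(j+\kappa+2\zeta)},\qquad b_{lj}=0\quad(l\neq j).$$
By \eqref{eq:symbol}, all these symbols are uniformly small when $|j|$ is large. So
it suffices to fix $j$ and to prove convergence uniformly in $l$. For $l=j$, we have
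$d^+_{jj}\to2(j+\kappa)$ and $d^-_{jj}/\eps\to\Omega(j+\kappa+2\zeta)/2$. For large
$|l|$, both $|d^\pm_{lj}|$ exceed $1$. For each of the finitely many other values of
$l$, we have $d^-_{lj}\to l-j\neq0$ and $d^+_{lj}\to l+j+2\kappa\neq0$. Hence
$\sup_{l\neq j}|b^\eps_{lj}|=O(\eps)$, and the claim follows.

\medskip
{\em Third step } Let $W_0(\theta,x)=w(\theta+x)$. By \eqref{eq:averages}, we have
$M(QW_0)=\Omega Pw$, that is, $(QW_0)_{jj}=\Omega(Pw)_j$. So \eqref{eq:bloch} means
that
$$(I+B(\zeta_0)Q)W_0=0.$$
On the other hand, $\norm{B(\zeta)}\to0$ as $\im\zeta\to+\infty$. By the analytic
Fredholm theorem, there is a closed disc $\Delta$ centered at $\zeta_0$, contained
in the upper half plane, such that $I+B(\zeta)Q$ is invertible on $\partial\Delta$.
For small $\eps$, the operators $I+B_\eps(\zeta)Q_\eps$ then have uniformly bounded
inverses on $\partial\Delta$.

Suppose that they are invertible on the whole of $\Delta$ for arbitrarily small
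$\eps$. By the maximum principle, their inverses at $\zeta_0$ are uniformly bounded.
This is impossible, because $(I+B_\eps(\zeta_0)Q_\eps)W_0\to0$. By the Fredholm
alternative, for each small $\eps$ there exist $\zeta\in\Delta$ and $W\neq0$ such
that $W=-B_\eps(\zeta)Q_\eps W$. Since $Q_\eps$ is smooth and $B_\eps(\zeta)$ gains
one derivative, $W$ is smooth.

\medskip
{\em Fourth step } When $t$ increases by $2\pi/\omega_\eps$, the solution
\eqref{eq:ansatz} is multiplied by a constant of modulus
$\exp(-2\pi\eps\Omega\im\zeta/\omega_\eps)\neq1$. When $x$ increases by $2\pi$, it is
multiplied by $e^{2\pi i\kappa_\eps}$, so it is $2\pi n_\eps$-periodic. The
coefficient of \eqref{eq:linear} is even in $x$ and in $t$. Thus $v(t,x)-v(t,-x)$ is
also a solution. It is not zero, because
$e^{2\pi i\kappa_\eps}\neq e^{-2\pi i\kappa_\eps}$. Replacing $t$ by $-t$ if
necessary, we obtain a multiplier of modulus less than $1$.
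\finproof

\section{Nonrecurrent solutions to semilinear string equations}\label{sec:main}
We return to Equation \eqref{eq:string}.

\begin{theorem}\label{theo:main}
{\bf (Nonrecurrent solution of an equation with a nonexceptional nonlinearity)}
Let $g$ be odd and real analytic, and assume that $g$ is neither linear nor of the
form $A\sinh(\beta u)$. For every $\delta>0$, there exist a smooth nonstationary
periodic solution $u_*$ to \eqref{eq:string}, a smooth solution $u\neq u_*$ defined
for $t\geq0$, and a number $\gamma>0$, such that $|u(t,x)|\leq\delta$ for $t\geq0$
and
\begin{equation}\label{eq:converge}
\sup_{t\geq0}\,e^{\gamma t}\norm{\bu(t)-\bu_*(t)}_{\HH^k}<\infty
\qquad\text{for every }k\geq0.
\end{equation}
The solution $u$ is not recurrent. In particular, it is not the restriction of an
almost periodic or almost automorphic function.
\end{theorem}

The passage from the linearized equation to the nonlinear one is the classical
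Lyapunov--Perron construction of a strong stable manifold. We include it in the form
that we need.

\begin{lemma}\label{lem:stable}
Let $u_*$ be a smooth $T$-periodic solution to \eqref{eq:string}. Assume that
$v_{tt}-v_{xx}+g'(u_*)v=0$ has a smooth complex solution $v\neq0$, odd and
$2\pi$-periodic in $x$, with $v(t+T,x)=\rho\,v(t,x)$ and $|\rho|<1$. Then there exist
smooth solutions $u\neq u_*$ on $[0,\infty)$ which satisfy \eqref{eq:converge} for
some $\gamma>0$, and for which $\sup_{t\geq0}\norm{\bu(t)-\bu_*(t)}_\HH$ is
arbitrarily small.
\end{lemma}
\proof
With the origin of $\HH$ placed at $\bu_*(0)$, write the time $T$ map of
\eqref{eq:string} as $z\mapsto\MM z+\mathcal N(z)$, where $\mathcal N(0)=0$ and
$D\mathcal N(0)=0$. The operator $\MM$ is the time $T$ map of the linearized
equation. It is invertible, and $\rho$ is an eigenvalue of its complexification. By
Duhamel's formula, $\MM-S(T)$ is bounded from $\HH$ to $\HH^1$, hence compact on
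$\HH$. As $S(T)$ is unitary and $\MM$ is invertible, the analytic Fredholm theorem
shows that the spectrum of $\MM$ is discrete in the open unit disc.

Choose $\sigma\in(|\rho|,1)$ such that the circle of radius $\sigma$ does not meet
the spectrum. Let $\pi_-\neq0$ and $\pi_+$ be the real spectral projections for the
inside and the outside of this circle. There exist $\sigma_-<\sigma<\sigma_+$ and
$C$ such that
$$\norm{\MM^k\pi_-}\leq C\sigma_-^k,\qquad
\norm{\MM^{-k}\pi_+}\leq C\sigma_+^{-k},\qquad k\geq0.$$
For a small nonzero $e\in\pi_-\HH$, consider the equation
$$z_k=\MM^ke+\sum_{j=0}^{k-1}\MM^{k-1-j}\pi_-\mathcal N(z_j)
-\sum_{j=k}^{\infty}\MM^{k-1-j}\pi_+\mathcal N(z_j),\qquad k\geq0.$$
The Lipschitz constant of $\mathcal N$ is arbitrarily small near $0$. So the right
hand side is a contraction of the ball of radius $2C\norm e$ for the norm
$\sup_k\sigma^{-k}\norm{z_k}$. Its fixed point satisfies
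$z_{k+1}=\MM z_k+\mathcal N(z_k)$ and $\pi_-z_0=e\neq0$. The solution $u$ with initial
state $\bu_*(0)+z_0$ therefore exists for all $t\geq0$, and
$$\norm{\bu(t)-\bu_*(t)}_\HH\leq C'\norm e\exp(-\gamma t),\qquad
\gamma=-\frac{\log\sigma}{T}.$$

Letting the final time tend to infinity in Duhamel's formula, we get
$$\bu(t)-\bu_*(t)=\int_t^\infty S(t-s)\bigl(0,\,g(u(s))-g(u_*(s))\bigr)\,ds .$$
If \eqref{eq:converge} holds for some $k$, then $g(u)-g(u_*)$ is $O(\exp(-\gamma s))$
in the algebra $H^{k+1}(\T)$, and this formula gives \eqref{eq:converge} for $k+1$.
By induction, it holds for all $k$. Smoothness in $t$ follows from the equation.
\finproof

\proofof{Theorem \ref{theo:main}}
Let $\delta_0$ be given by Proposition \ref{prop:rigid}. Apply Proposition
\ref{prop:exist} to the sequence $\eps=n^{-2}$, with the bound
$\min(\delta_0,\delta/4)$ on the profile. The resulting profile is unstable. For
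large $n$ in the subsequence,
$$u_*(t,x)=U_\eps(n\omega_\eps t,nx)$$
is a smooth solution to \eqref{eq:string} with period $T=2\pi/(n\omega_\eps)$. It is
not stationary, because $\partial_\theta V_\eta\neq0$, and $|u_*|\leq3\delta/4$. Let
$v$ be given by Proposition \ref{prop:floquet} with $n_\eps=n$. Then $v(nt,nx)$
satisfies the hypothesis of Lemma \ref{lem:stable}, which provides $u$. This
solution is not recurrent by Lemma \ref{lem:nonrec}.
\finproof

\begin{theorem}\label{theo:rigidity}
{\bf (Equations all of whose solutions are recurrent)}
Let $g$ be odd and real analytic. If every solution to \eqref{eq:string} exists for
all $t\geq0$ and is recurrent, then either $g(u)=mu$ with $m>-1$, or
$g(u)=A\sinh(\beta u)$ with $A,\beta>0$.
\end{theorem}
\proof
By Theorem \ref{theo:main}, $g$ is exceptional. If $g(u)=mu$ with $m\leq-1$, there is
a solution $y(t)\sin x$ with $y(t)\to+\infty$, and it is not recurrent. Assume that
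$g(u)=A\sinh(\beta u)$ with $A<0<\beta$. The Taylor series shows that
$2F(u)-ug(u)\geq0$. A large multiple of $(\sin x,0)$ has energy $E<0$, and the
corresponding solution satisfies
$$\frac{d^2}{dt^2}\int_0^\pi\frac{u^2}2\,dx
=-2E+\int_0^\pi\bigl(2u_t^2+2F(u)-ug(u)\bigr)\,dx\geq-2E>0 .$$
If it exists for all $t\geq0$, its norm tends to infinity, and it is not recurrent.
\finproof

\begin{remark}
For $g(u)=mu$ with $m>-1$, all solutions are almost periodic, by their Fourier
expansion. The other equation left by Theorem \ref{theo:rigidity} is completely
integrable \cite{mckean}, and we do not prove a converse statement for it here.
Integrability alone does not ensure recurrence, since Theorem \ref{theo:main}
applies to the sine-Gordon equation.
\end{remark}

For pure powers, an additional scaling lets us prescribe the energy up to an
arbitrarily small error. The case $p=3$ is the cubic string.

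\begin{theorem}\label{theo:power}
{\bf (Nonrecurrent solutions on a dense set of energy levels)}
Let $g(u)=u^p$, where $p\geq3$ is an odd integer. Every nonempty open interval of
$(0,\infty)$ contains the energy of a smooth global solution to \eqref{eq:string}
which converges exponentially to a periodic solution as $t\to+\infty$ and is not
recurrent.
\end{theorem}
\proof
Propositions \ref{prop:rigid} and \ref{prop:exist} give solutions $U_\eps$, along a
sequence $\eps\to0$, with an unstable limit profile. The quantity
$$E_\eps=\int_0^\pi\Bigl(\frac{\omega_\eps^2}2(\partial_\theta U_\eps)^2
+\frac12(\partial_xU_\eps)^2+\eps F(U_\eps)\Bigr)\,dx$$
does not depend on $\theta$. Multiplying \eqref{eq:weak} by $U_\eps$ and integrating,
we see that the contributions of its first two terms have the same mean in $\theta$,
up to $O(\eps)$. Therefore
$$E_\eps\to E_0:=\frac1{2\pi}\int_0^{2\pi}\!\!\int_0^\pi
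(\partial_\theta V_\eta)^2\,dx\,d\theta>0 .$$
For any integer $n\geq1$, the function
$$u_*(t,x)=(n^2\eps)^{1/(p-1)}\,U_\eps(n\omega_\eps t,nx)$$
is a periodic solution to \eqref{eq:string}. Its energy is
$n^{(2p+2)/(p-1)}\eps^{2/(p-1)}E_\eps$, and
$g'(u_*)=n^2\eps\,g'(U_\eps(n\omega_\eps t,nx))$. Given $E>0$, take
$$n=n_\eps=\Bigl\lfloor\Bigl(\frac{E}{E_0\,\eps^{2/(p-1)}}\Bigr)^{(p-1)/(2p+2)}
\Bigr\rfloor .$$
Then $n_\eps\to\infty$, and the energy of $u_*$ tends to $E$. For small $\eps$,
Proposition \ref{prop:floquet} and Lemmas \ref{lem:stable} and \ref{lem:nonrec} give,
as before, a smooth nonrecurrent solution $u$ which converges exponentially to $u_*$.
It is global because $F\geq0$, and it has the same energy as $u_*$ by conservation of
energy.
\finproof

\end{document}
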